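\documentclass[a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\setlist[enumerate]{label={\rm(\alph*)}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
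\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\bK}{\overline{\mathrm{K}}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\TCp}{\mathrm{TC}^{-}_{\mathrm{poly}}}
\newcommand{\TPp}{\mathrm{TP}_{\mathrm{poly}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\BGL}{\mathrm{BGL}}
\newcommand{\hBGL}{\mathrm{B}\widehat{\mathrm{GL}}_\infty}
\newcommand{\B}{\mathrm{B}}
\newcommand{\form}{\mathrm{L}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Art}{\mathbf{Art}}
\newcommand{\Coh}{\mathbf{Coh}}
\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\PFMP}{\mathbf{PFMP}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Fct}{Fct}
\DeclareMathOperator{\Spec}{Spec}
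\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator*{\colim}{colim}

\title{The tangent complex of K-theory over the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We determine the abelian formal moduli problem generated by algebraic K-theory over any connective Noetherian $\EE_\infty$-ring, including the sphere spectrum and all fields. This answers a question of Hennion, who treated fields of characteristic $0$. The answer is a decompletion of negative cyclic homology, and the universal map is the Goodwillie--Jones Chern character. In characteristic $p$, the tangent complex of the K-theory of a smooth variety is its negative cyclic homology.

We deduce a Loday--Quillen--Tsygan theorem for the spectral formal group of $\GL_\infty$, valid in every characteristic.

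The proof rests on an excision theorem and on an infinitesimal description of topological Hochschild homology by the Tate-valued Frobenius.
\end{abstract}
\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

The search for a Lie algebra of algebraic K-theory goes back to Bloch \cite{bloch}. Goodwillie \cite{goodwillie} showed that the relative K-theory of a nilpotent extension is rationally cyclic homology, and Dundas and McCarthy \cite{DM} identified the linear part of the integral theory with topological Hochschild homology. Relative K-theory is not a formal group, however, since it fails the Schlessinger condition. Hennion \cite{hennion} forces this condition and proves that, over a field $k$ of characteristic $0$, the tangent complex of the result is the shifted cyclic homology $\Sigma\HC(A/k)$ (see also \cite{pridham} for related ideas). He asks what happens over the sphere spectrum. The present article answers that question.

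The case of a tensor algebra suggests what to expect. The reduced Hochschild homology of the tensor algebra on a vector space $V$ is $\bigoplus_{n\geq 1} S^1_+\otimes_{C_n}V^{\otimes n}$. Its shifted cyclic homology and its negative cyclic homology are
\[
 \bigoplus_{n\geq1}\Sigma(V^{\otimes n})_{hC_n}\qquad\text{and}\qquad\bigoplus_{n\geq1}\Sigma(V^{\otimes n})^{hC_n}.
\]
These agree in characteristic $0$, so Hennion's theorem has two natural extensions. We will see that the second is the correct one.

Let $R$ be a connective Noetherian $\EE_\infty$-ring. Our test objects are the Artinian $\EE_\infty$-algebras $B=R\oplus\m$: the module $\m$ is connective, $\bigoplus_i\pi_i\m$ is finitely generated, and $\pi_0\m$ is nilpotent. For a connective $\EE_1$-algebra $A$ over $R$, consider the functor
\[
 \bK_A\colon B\mapsto\fib\bigl(\K(A\otimes_RB)\to\K(A)\bigr).
\]
It maps universally to a spectrum-valued functor $\form\bK_A$ that satisfies the Schlessinger condition. The tangent complex of K-theory is the exact functor $\T_{\K(A)}\colon M\mapsto\form\bK_A(R\oplus M)$ on coherent $R$-modules. Over a field it is determined by its value on the field, and in characteristic $0$ this value is Hennion's tangent complex.

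We denote by $\TCp(-/R;M)$ the non-abelian derived functor of $A\mapsto(\THH(A/R)\otimes_RM)^{hS^1}$, formed with resolutions by free non-unital algebras. We define $\TPp$ in the same way from the Tate construction.

\begin{thmintro}[see Theorem \ref{thm:main}]\label{intro:main}
Let $R$ be a connective Noetherian $\EE_\infty$-ring and $A$ a connective $\EE_1$-algebra over $R$. The Goodwillie--Jones Chern character lifts to a map
\[
 \ch\colon\bK_A(B)\to\TCp(A/R;\m)
\]
which is universal among maps from $\bK_A$ to a formal moduli problem. In particular
\[
 \T_{\K(A)}(M)\simeq\TCp(A/R;M).
\]
\end{thmintro}

The answer is computable. Over a field, $\TPp$ is the co-periodic cyclic homology $\overline{\HP}$ that was suggested by Kontsevich and developed by Kaledin \cite{kaledin}. Closely related decompletions are studied by Mao \cite{mao}, whose notation we follow.

\begin{corintro}\label{intro:cor}
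\begin{enumerate}
\item There is a cofiber sequence
\[
 \Sigma(\THH(A/R)\otimes_RM)_{hS^1}\to\T_{\K(A)}(M)\to\TPp(A/R;M).
\]
The last term is torsion, and it vanishes when $R$ is a $\Q$-algebra.
\item For an ordinary algebra $A$ over a field $k$ of characteristic $p$, this sequence reads
\[
 \Sigma\HC(A/k)\to\T_{\K(A)}(k)\to\overline{\HP}(A/k).
\]
For a smooth separated $k$-scheme $X$ of finite type, we have $\T_{\K(X)}(k)\simeq\HC^-(X/k)$.
\item If $R=A=\Ss$ and $\bigoplus_i\pi_iM$ is finite, then $\T_{\K(\Ss)}(M)\simeq M^{hS^1}$.
\item Over a field $k$ of characteristic $p$, the determinant on $\K_1$ does not extend to a natural map of spectra $\K(B)\to\mathrm{pic}(B)$ on Artinian $\EE_\infty$-algebras.
\end{enumerate}
\end{corintro}

Our method also computes the homology of the formal group of $\GL_\infty(A)$. Let $k$ be a field and let $\hBGL(A)$ be the functor $B\mapsto\fib(\BGL_\infty(A\otimes_kB)\to\BGL_\infty(A))$. We write $\Dist$ for the complex of distributions of such a functor (Definition \ref{df:ell}). In characteristic $0$, $\Dist(\hBGL(A))$ is the Chevalley--Eilenberg homology of $\mathfrak{gl}_\infty(A)$. Let $\Gamma^r$ be the endofunctor of $\Mod_k$ that preserves filtered colimits and sends a perfect complex $V$ to $(V^{\otimes r})^{hS_r}$.

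\begin{thmintro}\label{intro:LQT}
For any field $k$ and any connective unital $\EE_1$-algebra $A$ over $k$, the Chern character induces an equivalence
\[
 \Dist\bigl(\hBGL(A)\bigr)\simeq\bigoplus_{r\geq0}\Gamma^r\bigl(\TCp(A/k;k)\bigr).
\]
\end{thmintro}

\noindent In characteristic $0$ this is the formula of Loday--Quillen \cite{LQ} and Tsygan \cite{tsygan}.

\subsection*{Structure of the proof}
Both sides of Theorem \ref{intro:main} commute with sifted colimits in $A$, so we may assume that $A$ is free on a spectrum $V$. In characteristic $0$, a formal moduli problem vanishes as soon as its distributions do. In general we only have such a criterion for functors that carry a positive grading (Proposition \ref{prop:detect}).

The K-theory of a free algebra has no evident grading of this kind, because the constant group $\GL_\infty(A)$ mixes the weights. We remove this group with an excision theorem (Theorem \ref{thm:excision}), which takes the place of Wodzicki's theorem in \cite{hennion}. Its proof adapts the strategy of Suslin and Wodzicki \cite{SW}, together with the use of central elements as in \cite{NeS}.

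After excision, the distributions split into polynomial functors of $V$, and it suffices to compare first derivatives in $V$. On derivatives, the Chern character becomes the map
\[
 \THH(B)\to B\times\prod_pB^{tC_p}
\]
given by the multiplication and the Tate-valued Frobenius. We show that its reduced part is an equivalence on distributions (Theorem \ref{thm:frobenius}). This comes down to a fact about the free loop space of the classifying space of a symmetric group: after inverting an Euler class, only two of its components contribute.

\subsection*{Possible generalizations}
We use that $A$ is connective and that $R$ is Noetherian, and we have not tried to remove these hypotheses. We work with $\EE_\infty$ test algebras, as one must over the sphere. Simplicial commutative algebras have a determinant, so Corollary \ref{intro:cor}(d) shows that they lead to a different problem, which we do not treat.

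\subsection*{Notations}
\begin{itemize}
\item We work with $\infty$-categories. An undecorated tensor product is taken over $\Ss$. We write $\Map$ and $\Nat$ for spectra of maps and of natural transformations, and $\Hom$ for mapping spaces.
\item The ring $R$ is fixed: it is connective, $\pi_0R$ is Noetherian, and each $\pi_iR$ is finitely generated. The letter $\kappa$ denotes a residue field of $\pi_0R$.
\item $\Coh_R$ is the category of $R$-modules $M$ with $\bigoplus_i\pi_iM$ finitely generated over $\pi_0R$. Such modules are almost perfect \cite[\S7.2.4]{HA}.
\item $\Art_R$ is the category of Artinian algebras $B=R\oplus\m$. We write $\tau_{\leq c}B$ for $R\oplus\tau_{\leq c}\m$, and $\Spec B$ for $\Hom(B,-)$. The larger category $\Art_R^+$ consists of the connective augmented algebras all of whose truncations are Artinian. It is closed under $\otimes_R$.
\item $S_r$ is the symmetric group and $\rho_r$ its reduced real permutation representation. We denote by $e_r$ the Euler class of $\rho_r\otimes\mathbb C$. The functor $\Sym^r$ is $N\mapsto(N^{\otimes_Rr})_{hS_r}$.
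\end{itemize}

\section{Relative K-theory and polynomial cyclic homology}

This section gathers the known results that we need and constructs the map of Theorem \ref{intro:main}.

\subsection{Relative K-theory}

A map of connective ring spectra $C\to C'$ with fiber $I$ is a \emph{nilpotent extension} if it is surjective on $\pi_0$ with nilpotent kernel. We write $\K(C,I)$ for the fiber of $\K(C)\to\K(C')$, and likewise for other invariants. The spectrum $\K(C,I)$ is connected.

\begin{thm}[\cite{goodwillie,DGM}]\label{thm:DGM}
For a nilpotent extension, there are natural equivalences $\K(C,I)\simeq\TC(C,I)$ and $\K(C,I)\otimes\Q\simeq\Sigma\THH(C,I)_{hS^1}\otimes\Q$.
\end{thm}

\begin{lem}\label{lem:sifted}
Relative K-theory commutes with any sifted colimit of nilpotent extensions whose colimit is again a nilpotent extension.
\end{lem}
\begin{proof}
It suffices to check this rationally and modulo each prime. The functor $\THH$ preserves sifted colimits, and $\TC/p$ preserves colimits of connective cyclotomic spectra \cite[Thm.~2.7]{CMM}. We conclude with Theorem \ref{thm:DGM}.
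\end{proof}

From now on $A$ may be non-unital, with unitalization $A^+=R\oplus A$. We set
\[
 \bK_A(B)=\fib\bigl(\K(A^+\otimes_RB,A^+\otimes_R\m)\to\K(B,\m)\bigr),\qquad \THH(A/R)=\fib\bigl(\THH(A^+/R)\to R\bigr).
\]
When $A$ is unital we have $A^+\simeq R\times A$, and these agree with the usual definitions. The trace to $\TC$, followed by $\TC\to\THH^{hS^1}$ and by the projection to Hochschild homology relative to $B$, gives the Goodwillie--Jones Chern character
\begin{equation}\label{eq:GJ}
 \bK_A(B)\to\bigl(\THH(A/R)\otimes_R\m\bigr)^{hS^1}.
\end{equation}

\paragraph{Free algebras}
For a connective spectrum $V$, let $\Ss\langle V\rangle=\bigoplus_{n\geq0}V^{\otimes n}$, and let $A(V)$ be the augmentation ideal of $R\otimes\Ss\langle V\rangle$. We have
\[
 \THH(\Ss\langle V\rangle)\simeq\Ss\oplus\bigoplus_{n\geq1}\THH(V)_n,\qquad\THH(V)_n=S^1_+\otimes_{C_n}V^{\otimes n}.
\]
When $V$ is a suspension spectrum, this is the suspension spectrum of a cyclic bar construction. The Frobenius $\varphi_p$ is then induced by the homeomorphism onto the $C_p$-fixed points that raises a cyclic word to its $p$-th power (see \cite{HM} and \cite[\S IV.3]{NS}).

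\subsection{Polynomial negative cyclic homology}

The category of connective non-unital $\EE_1$-algebras over $R$ is freely generated under sifted colimits by the algebras $A(\Ss^{\oplus d})$.

\begin{df}
For $M\in\Coh_R$, we denote by $\TCp(-/R;M)$ and $\TPp(-/R;M)$ the functors that preserve sifted colimits and agree on the algebras $A(\Ss^{\oplus d})$ with $(\THH(-/R)\otimes_RM)^{hS^1}$ and $(\THH(-/R)\otimes_RM)^{tS^1}$ respectively.
\end{df}

Both functors are exact in $M$, and they come with comparison maps to the functors from which they are derived. By Lemma \ref{lem:sifted}, $\bK_A(B)$ preserves sifted colimits in $A$. Hence \eqref{eq:GJ} lifts canonically to
\[
 \ch\colon\bK_A(B)\to\TCp(A/R;\m).
\]

\begin{lem}\label{lem:free}
For $V$ a finite connective spectrum, there are natural equivalences
\[
 \TCp(A(V)/R;M)\simeq\bigoplus_{n\geq1}\bigl(\THH(V)_n\otimes M\bigr)^{hS^1}\simeq\bigoplus_{n\geq1}\Sigma(V^{\otimes n}\otimes M)^{hC_n}.
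\]
\end{lem}
\begin{proof}
The second equivalence is the Wirthm\"uller isomorphism. If $V=\Ss^{\oplus d}$, the spectra $\THH(V)_n\otimes M$ are uniformly bounded, so homotopy fixed points commute with their sum. This gives the first equivalence for such $V$. The left-hand side is left Kan extended from these spectra, so we get a natural map for all $V$.

If $V_\bullet$ is an $s$-skeletal simplicial object, then $V_\bullet^{\otimes n}$ is $ns$-skeletal. Its realization is a finite colimit and commutes with homotopy fixed points. Both sides therefore preserve such realizations. Every finite connective spectrum is built from the $\Ss^{\oplus d}$ in this way, since a cofiber is the realization of a $1$-skeletal bar construction.
\end{proof}

For an ordinary algebra $A$ over a field $k$, recall that $\HP(A/k)$ is the product totalization of the periodic cyclic bicomplex, whose rows are the Tate complexes of $C_n$ acting on $A^{\otimes_k n}$. The co-periodic theory $\overline{\HP}(A/k)$ is the sum totalization.

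\begin{prop}\label{prop:kaledin}
\begin{enumerate}
\item The fiber of $\TCp(A/R;M)\to\TPp(A/R;M)$ is $\Sigma(\THH(A/R)\otimes_RM)_{hS^1}$. The spectrum $\TPp(A/R;M)$ is torsion, and it vanishes if $R$ is a $\Q$-algebra.
\item For an ordinary algebra $A$ over a field $k$, we have $\TPp(A/k;k)\simeq\overline{\HP}(A/k)$, compatibly with the maps to $\HP(A/k)$.
\end{enumerate}
\end{prop}
\begin{proof}
Homotopy orbits preserve sifted colimits. On a free algebra, $\TPp$ is a sum of Tate constructions of finite groups with bounded coefficients. This proves (a).

The Hochschild homology of a free algebra is bounded, so its periodic homology is the sum of its weight pieces. Each weight involves finitely many rows. Hence (b) holds for free algebras. In general, choose a free simplicial resolution $P_\bullet\to A$. It is a homotopy equivalence of simplicial vector spaces, so $P_\bullet^{\otimes_k n}\to A^{\otimes_k n}$ is a $C_n$-equivariant homotopy equivalence. It thus induces a quasi-isomorphism on each row. The filtration of the sum totalization by rows is exhaustive and bounded below, and (b) follows.
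\end{proof}

\section{Formal deformation problems}

We now develop the tools that will show that a functor has trivial formalization. We refer to \cite{BM,BCN} for spectral formal moduli problems in general, but we will not use their classification by partition Lie algebras.

\subsection{Abelian formal moduli problems}

\begin{df}
Let $\PFMP=\Fct(\Art_R,\Sp)$. A functor $G\in\PFMP$ is a \emph{formal moduli problem} if $G(R)\simeq0$ and if
\[
 G(R\times_BB')\to G(B')\to G(B)
\]
is a fiber sequence whenever $B'\to B$ is surjective on $\pi_0$.
\end{df}

This is the definition of \cite{hennion}, in its version with values in spectra. Formal moduli problems are closed under limits and colimits in $\PFMP$. The inclusion therefore has a left adjoint $\form$, which preserves colimits as an endofunctor of $\PFMP$.

For a formal moduli problem $G$, the functor $M\mapsto G(R\oplus M)$ extends uniquely from connective modules to an exact functor $\T G\colon\Coh_R\to\Sp$, its \emph{tangent complex}. Conversely, for any exact $T\colon\Coh_R\to\Sp$, the functor $B\mapsto T(\m)$ is a formal moduli problem with tangent complex $T$. This applies to $\TCp(A/R;-)$.

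\begin{df}
A functor $F\in\PFMP$ is \emph{acyclic} if $F(R)\simeq0$ and $\form F\simeq0$. A map is a \emph{formal equivalence} if its cofiber is acyclic. A map of space-valued functors is a \emph{formal homology equivalence} if $\Sigma^\infty_+$ takes it to a formal equivalence.
\end{df}

\begin{lem}\label{lem:ideal}
\begin{enumerate}
\item The pointwise tensor product of an acyclic functor with any functor is acyclic. Hence formal homology equivalences are stable under colimits and finite products.
\item Let $F\to F'$ be a map of functors with connective values. If $\Omega^\infty F\to\Omega^\infty F'$ is a formal homology equivalence, then $F\to F'$ is a formal equivalence.
\end{enumerate}
\end{lem}
\begin{proof}
Extend a formal moduli problem $G$ to $\Art_R^+$ by $G(B)=\lim_cG(\tau_{\leq c}B)$. Let $B'\to B$ be a $\pi_0$-surjection in $\Art^+_R$ with fiber $J$. The tower of fibers of $\tau_{\leq c}B'\to\tau_{\leq c}B$ is interleaved with the tower $\tau_{\leq c}J$. Hence $G(R\oplus J)\to G(B')\to G(B)$ is still a fiber sequence, and $G$ preserves pullbacks along $\pi_0$-surjections.

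It follows that, for $B_0\in\Art_R$, the functor $G(B_0\otimes_R-)$ is the sum of a constant functor and a formal moduli problem. For $F$ acyclic we get
\[
 \Nat(F\otimes\Sigma^\infty_+\Spec B_0,G)\simeq\Nat(F,G(B_0\otimes_R-))\simeq0.
\]
The functors $\Sigma^\infty_+\Spec B_0$ and their shifts generate $\PFMP$ under colimits, which proves (a).

By (a), formal homology equivalences are preserved by iterated bar constructions. We deduce (b) from the formula $F\simeq\colim_j\Sigma^{-j}\Sigma^\infty\Omega^\infty\Sigma^jF$.
\end{proof}

We also need the fact that elements of $\m$ are nilpotent in a coherent way. Let $P_w$ be the quotient of the free algebra $\Sym(R)$ by the powers $\Sym^r$ with $r>w$.

\begin{lem}\label{lem:nilp}
For $B\in\Art_R$, the map $\colim_w\Hom(P_w,B)\to\Hom(\Sym(R),B)\simeq\Omega^\infty\m$ is an equivalence, where all maps are augmented.
\end{lem}
\begin{proof}
Refine the Postnikov tower of $\m$ by the powers of $\pi_0\m$. This writes $B$ as a finite tower of square-zero extensions of $R$, each pulled back from a map $R\to R\oplus\Sigma M$ with $M$ connective and coherent \cite[\S7.4.1]{HA}. Both sides preserve pullbacks, so we may assume $B=R\oplus M$, with $M$ being $c$-truncated.

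The cotangent complex of $P_w$ at the augmentation is graded. It has the form $R\oplus Q_w$, with $R$ in weight $1$ and $Q_w$ in weights $>w$. Its homotopy groups are finitely generated, so $\tau_{\leq c}Q_w$ has finitely many weights. Hence $Q_{w'}\to\tau_{\leq c}Q_w$ is null for $w'\gg w$, and $\colim_w\Map_R(Q_w,M)\simeq0$.
\end{proof}

\subsection{Distributions}

\begin{df}\label{df:ell}
For $F\in\PFMP$ and $M$ a bounded $R$-module, we set
\[
 \ell(F)(M)=\int^{B\in\Art_R}F(B)\otimes\Map_R(B,M),\qquad\ell_\kappa(F)=\ell(F)(\kappa)\in\Mod_\kappa.
\]
When $R=k$ is a field and $X$ is a space-valued functor, we write $\Dist(X)=\ell_k(\Sigma^\infty_+X)$.
\end{df}

Thus $\ell$ preserves colimits and sends $\Sigma_+^\infty\Spec B$ to $\Map_R(B,-)$. If $F(R)\simeq0$, we may replace $B$ by $\m$ in the coend. The Yoneda lemma then gives, for every exact $T\colon\Coh_R\to\Sp$,
\begin{equation}\label{eq:adj}
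 \Nat\bigl(F,\,B\mapsto T(\m)\bigr)\simeq\Nat(\ell F,T).
\end{equation}

\begin{lem}\label{lem:ell}
\begin{enumerate}
\item The functor $\ell F$ vanishes on $\Coh_R$ if and only if $\ell_\kappa F\simeq0$ for all $\kappa$. This holds when $F$ is acyclic.
\item The functor $\ell_\kappa\colon\PFMP\to\Mod_\kappa$ is symmetric monoidal. If $\Oo$ denotes the functor $B\mapsto B$, then evaluation of linear forms gives a map of $\EE_\infty$-algebras $\ell_\kappa(\Oo)\to\kappa$.
\end{enumerate}
\end{lem}
\begin{proof}
The functor $\ell F$ is exact. It commutes with filtered colimits of discrete modules, because each $B$ is almost perfect. For a prime $\mathfrak p$ of $\pi_0R$, the cokernel of $\pi_0R/\mathfrak p\to\kappa(\mathfrak p)$ is a filtered union of finitely generated modules of smaller support. The first claim of (a) follows by Noetherian induction. For the second, take $T=\ell F$ in \eqref{eq:adj}.

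For $B\in\Art_R^+$, the complex $B\otimes_R\kappa$ is connective with finite-dimensional homotopy groups. So $B\mapsto\Map_R(B,\kappa)$ is symmetric monoidal on $\Art_R^+$, compatibly with the pairing $B\otimes\Map_R(B,\kappa)\to\kappa$. It extends to a symmetric monoidal colimit-preserving functor on $\Fct(\Art^+_R,\Sp)$. Here Day convolution is the pointwise product, as $\otimes_R$ is the coproduct of $\Art_R^+$.

The restriction of $\Spec B$ to $\Art_R$ is $\colim_c\Spec\tau_{\leq c}B$, and $\colim_c\Map_R(\tau_{\leq c}B,\kappa)\simeq\Map_R(B,\kappa)$. Hence this extension is the composite of $\ell_\kappa$ with the restriction to $\Art_R$. The restriction is a symmetric monoidal localization, and (b) follows.
\end{proof}

\subsection{Weights}

Let $\Art_R^{\gr}$ be the category of $\mathbb N$-graded augmented algebras $B=\bigoplus_nB_n$ whose underlying algebra $UB$ is Artinian. For $H\colon\Art^{\gr}_R\to\Sp$, let $U_!H\in\PFMP$ be its left Kan extension along $U$, and set
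\[
 \ell_n(H)(M)=\int^{B\in\Art_R^{\gr}}H(B)\otimes\Map_R(B_n,M),\qquad\text{so that}\qquad\ell(U_!H)\simeq\bigoplus_{n\geq0}\ell_n(H).
\]
The proof of Lemma \ref{lem:ell}(b) shows that $H\mapsto(\ell_n(H)(\kappa))_n$ is a symmetric monoidal functor to graded $\kappa$-modules.

The truncation $B\mapsto B/B_{>n}$ is left adjoint to the inclusion of the algebras of weights $\leq n$. Left Kan extension along the truncation is therefore restriction to these algebras. In particular, $\ell_n(H)$ only depends on the restriction of $H$ to algebras of weights $\leq n$.

\begin{df}
A functor $F\in\PFMP$ is \emph{positively graded} if $F\simeq U_!H$ for some $H$ that vanishes on the algebras concentrated in weight $0$.
\end{df}

\begin{prop}\label{prop:detect}
A positively graded functor $F$ with $\ell_\kappa F\simeq0$ for all $\kappa$ is acyclic.
\end{prop}
\begin{proof}
Write $F=U_!H$. By Lemma \ref{lem:ell}(a), all the $\ell_n(H)$ vanish on $\Coh_R$. Let $G$ be a formal moduli problem, so that $\Nat(F,G)\simeq\Nat(H,GU)$. The functor $GU$ is the limit of the tower $B\mapsto G(U(B/B_{>n}))$, which is eventually constant for each $B$.

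The bottom term $G(B_0)$ receives no maps from $H$, since $H$ vanishes in weight $0$. For $n\geq1$, the fiber of $B/B_{>n}\to B/B_{>n-1}$ is the module $B_n$ with trivial multiplication. The $n$-th layer of the tower is therefore $B\mapsto\T G(B_n)$. As in \eqref{eq:adj}, maps from $H$ to this layer are given by $\Nat(\ell_nH,\T G)\simeq0$. Hence $\Nat(F,G)\simeq0$. Finally $F(R)\simeq H(R)\simeq0$.
\end{proof}

\paragraph{Computing Kan extensions}
For $B\in\Art_R$, let $B^\natural$ be the graded algebra with $B$ in weight $0$ and $\m$ in each positive weight. Augmented graded maps $B'\to B^\natural$ correspond to augmented maps $UB'\to B$.

\begin{lem}\label{lem:kan}
Let $H$ be a functor on connective augmented graded algebras with truncated augmentation ideal. Assume that, for each $c$, it preserves filtered colimits of algebras whose augmentation ideal is $c$-truncated. Then $U_!H(B)\simeq H(B^\natural)$.
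\end{lem}
\begin{proof}
Suppose that $\m$ is $c$-truncated. The value $U_!H(B)$ is a colimit over the graded Artinian algebras $B'\to B^\natural$. Those with $B'=\tau_{\leq c}B'$ form a cofinal subcategory $\mathcal J$. It has finite colimits, so it is filtered. It remains to see that the colimit of $\mathcal J$ is $B^\natural$.

Let $P_w(n)$ be $\tau_{\leq c}P_w$ with its generator placed in weight $n$. For $B'\in\mathcal J$ we have $\Omega^\infty\m'_n\simeq\colim_w\Hom(P_w(n),B')$. This holds for weight reasons if $n>0$, and by Lemma \ref{lem:nilp} if $n=0$. Using that lemma once more, we get
\[
 \colim_{B'\in\mathcal J}\Omega^\infty\m'_n\simeq\colim_w\Hom(P_w(n),B^\natural)\simeq\colim_w\Hom(P_w,B)\simeq\Omega^\infty\m.\qedhere
\]
\end{proof}

\paragraph{Linear stacks}
For an almost perfect $R$-module $N$, let $\V(N)$ be the functor $B\mapsto\Omega^\infty\Map_R(N,\m)$. If $N$ is graded, the same formula with graded maps defines a functor $\V(N)$ on $\Art_R^\gr$. Multiplication gives a map $\Sigma^\infty_+\V(N)(B)\to\Map_R(\Sym(N)_n,B_n)$, and thus an evaluation map
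\[
 \ell_n(\Sigma^\infty_+\V(N))(M)\to\Map_R(\Sym(N)_n,M).
\]

\begin{lem}\label{lem:linear}
If $N$ is concentrated in finitely many positive weights, the evaluation map is an equivalence.
\end{lem}
\begin{proof}
If $N$ is connective, then $\V(N)\simeq\colim_w\Spec\tau_{\leq w}(\Sym(N)/\Sym(N)_{>w})$, and the claim follows.

Assume now that $N$ is $(-j)$-connective with $j>0$, and argue by induction on $j$. Choose a cofiber sequence $\Sigma^{-j}P\to N\to N'$ with $P$ finite free and $N'$ being $(1-j)$-connective. Since $\Sigma^jP^\vee\otimes_R\m$ is connected, $\V(N')\to\V(N)$ is pointwise surjective on $\pi_0$. Hence $\V(N)$ is the realization of $\V(N^\bullet)$, where $N^\bullet$ is the \v Cech conerve of $N\to N'$. The terms $N^s\simeq N'\oplus(\Sigma^{1-j}P)^{\oplus s}$ are $(1-j)$-connective.

On the other hand, $N^\bullet$ is $1$-coskeletal, so $\Sym(N^\bullet)_n$ is $n$-coskeletal. Its totalization is a finite limit, equal to $\Sym(N)_n$. The functor $\Map_R(-,M)$ takes it to a realization, and the induction hypothesis applies.
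\end{proof}

\begin{cor}\label{cor:linear}
For any almost perfect $R$-module $N$, evaluation induces natural equivalences
\begin{align*}
 \ell_\kappa(\Sigma^\infty\V(N))&\simeq\bigoplus_{r\geq1}\Map_R(\Sym^rN,\kappa),\\
 \ell_\kappa(\Map_R(N,\m))&\simeq\bigoplus_{r\geq1}\colim_j\Sigma^{-j}\Map_R(\Sym^r(\Sigma^{-j}N),\kappa).
\end{align*}
\end{cor}
\begin{proof}
Place $N$ in weight $1$ and apply Lemmas \ref{lem:kan} and \ref{lem:linear}. The second formula follows from the first, because $\Map_R(N,\m)\simeq\colim_j\Sigma^{-j}\Sigma^\infty\V(\Sigma^{-j}N)$.
\end{proof}

\section{Excision}

In this section, $A$ is a connective unital $\EE_1$-algebra over $R$, and $I$ denotes $A\otimes_R\m$. Let $Y_N(B)$ be the fiber of $\BGL_N(A\otimes_RB)\to\BGL_N(A)$. It is the space of deformations of the module $A^N$ over $B$. We set $Y=\colim_NY_N=\hBGL(A)$.

\subsection{Statement}

The ring $R\oplus I$ is the pullback $R\times_A(A\otimes_RB)$. So $Y(B)$ is also the fiber of $\BGL_\infty(R\oplus I)\to\BGL_\infty(R)$.

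\begin{thm}\label{thm:excision}
Both maps
\[
 Y\to\Omega^\infty\K(R\oplus I,I)\to\Omega^\infty\K(A\otimes_RB,I)
\]
are formal homology equivalences. In particular, $\K(R\oplus I,I)\to\K(A\otimes_RB,I)$ is a formal equivalence.
\end{thm}

Let $\G(B)$ be the fiber of $\GL_1(B)\to\GL_1(R)$. We view the points of $\B\G(B)$ as invertible $B$-modules $\Lc$ that deform $R$. The following lemma says that this group kills the homology of vector bundles on which it acts with weight one.

\begin{lem}\label{lem:center}
Let $X$ be a space-valued functor with an action of $\B\G$. Let $\Ec$ assign to each $\xi\in X(B)$ a connective $B$-module $\Ec_\xi$, compatibly with base change and with coherent equivalences $\Ec_{\Lc\cdot\xi}\simeq\Lc\otimes_B\Ec_\xi$. Let $X'(B)$ be the space of pairs $(\xi,v)$ with $v\in\Omega^\infty(\Ec_\xi\otimes_B\m)$. Then $X'\to X$ is a formal homology equivalence.
\end{lem}
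\begin{proof}
The functor $X$ is a colimit of free $\B\G$-objects $\Spec B_0\times\B\G$, and colimits are stable under base change. So we may assume that $X$ is one of them. Then $\Ec$ is determined by a connective $B_0$-module. This module is a sifted colimit of finite free ones, and $X'$ commutes with such colimits. By Lemma \ref{lem:ideal}(a), we are reduced to the projection
\[
 (\Omega^\infty\m^{\oplus d})_{h\G}\to\B\G,
\]
where $\G$ acts by scaling. We must show that $F=(\Sigma^\infty\V(R^d))_{h\G}$ is acyclic. By Lemma \ref{lem:kan}, $F$ is the Kan extension of $B\mapsto(\Sigma^\infty\Omega^\infty B_1^{\oplus d})_{h\G(B_0)}$. It is thus positively graded, and it suffices to prove $\ell_\kappa F\simeq0$.

Identify $\G$ with $\V(R)$ by $x\mapsto1+x$. By Lemma \ref{lem:ell}(b) and Corollary \ref{cor:linear}, we have $\ell_\kappa F\simeq\kappa\otimes_D\bigoplus_{n\geq1}E_n$, where
\[
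 D=\ell_\kappa(\Sigma^\infty_+\G)\simeq\bigoplus_{r\geq0}C^*(\B S_r;\kappa),\qquad E_n=\Map_R(\Sym^n(R^d),\kappa).
\]
The ring $\pi_*D$ is graded commutative, and its augmentation is the projection onto $r=0$. Its action on $\pi_*E_n$ is dual to the coaction $\Sym^n(R^d)\to\Sym^n(R^d)\otimes_R\Sym(R)$ induced by $v\mapsto v+xv$. The component of degree $n$ in $x$ of this coaction is the diagonal $\Sym^n(R^d)\to\Sym^n(R^d)\otimes(\B S_n)_+$. Hence the class $1\in H^0(\B S_n;\kappa)\subset\pi_0D$ acts as the identity on $\pi_*E_n$, whereas it acts as zero on $\kappa$. So $\mathrm{Tor}^{\pi_*D}_*(\kappa,\pi_*E_n)=0$ for all $n\geq1$, and $\ell_\kappa F\simeq0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:excision}}

We write $h(X)=\form\Sigma^\infty_+X$. The group $\GL_N(A)$ acts on $Y_N$, so $\GL_\infty(\pi_0A)$ acts on $\pi_*h(Y)(B)$.

\begin{lem}\label{lem:elementary}
Elementary matrices act trivially on $\pi_*h(Y)(B)$.
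\end{lem}
\begin{proof}
Let $Y'_N(B)$ be the space of deformations of the split cofiber sequence $A^N\to A^{N+1}\to A$. The fiber of $Y'_N\to Y_N\times Y_1$ over $(x,z)$ is
\[
 \Omega^\infty\bigl(\Sigma\Map_{A\otimes_RB}(z,x)\otimes_B\m\bigr).
\]
Let $\B\G$ act on $Y_N\times Y_1$ by $\Lc\cdot(x,z)=(\Lc\otimes_Bx,z)$. Lemma \ref{lem:center} shows that $h(Y'_N)\simeq h(Y_N\times Y_1)$.

An elementary matrix $u_{i,N+1}(a)$ is an automorphism of the sequence that induces the identity on both ends. It therefore acts trivially on $\pi_*h(Y'_N)$. The stabilization $Y_N\to Y_{N+1}$ factors through $Y'_N$, so this matrix fixes every class that comes from $Y_N$. The same holds for $u_{N+1,j}(a)$, by exchanging the roles of $x$ and $z$.

Now take a class in $\pi_*h(Y)(B)$ and a matrix $u_{ij}(a)$. Choose $N\geq i,j$ such that the class comes from $Y_N$. It is then fixed by $[u_{i,N+1}(a),u_{N+1,j}(1)]=u_{ij}(a)$.
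\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:excision}]
Let $C\to C_0$ be either $A\otimes_RB\to A$ or $R\oplus I\to R$. Recall that the unit component of $\Omega^\infty\K(C)$ is the plus construction $\BGL_\infty(C)^+$ \cite[VI.7]{EKMM}. Let $X(B)$ be the fiber of $\BGL_\infty(C)\to\BGL_\infty(C_0)^+$. The map $X(B)\to\Omega^\infty\K(C,I)$ is a base change of the acyclic map $\BGL_\infty(C)\to\BGL_\infty(C)^+$. It is thus a homology equivalence for each $B$.

The space $X(R)$ is the fiber of $\BGL_\infty(C_0)\to\BGL_\infty(C_0)^+$, and so has the homology of a point. The map $X(B)\to X(R)$ has fiber $Y(B)$. Since $\form$ preserves colimits, $h(X)$ is the colimit of a local system on $X(R)$ with fiber $h(Y)$. The group $\pi_1X(R)$ acts through elementary matrices, hence trivially on homotopy groups by Lemma \ref{lem:elementary}. The spectral sequence of the skeletal filtration of $X(R)$ then gives $h(Y)\simeq h(X)$.

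So $Y\to\Omega^\infty\K(C,I)$ is a formal homology equivalence in both cases. The last assertion follows from Lemma \ref{lem:ideal}(b).
\end{proof}

\section{Hochschild homology and the Frobenius}

\subsection{Statement}

Let $\Hc(B)=\THH(B,\m)$. The multiplication $\THH(B)\to B$ and the cyclotomic Frobenius give $S^1$-equivariant maps
\[
 \varepsilon\colon\Hc\to\m,\qquad f_q=\varepsilon^{tC_q}\circ\varphi_q\colon\Hc\to\m^{tC_q}
\]
for each prime $q$. Here $S^1$ acts trivially on $\m$, and through $S^1\cong S^1/C_q$ on $\m^{tC_q}$.

\begin{thm}\label{thm:frobenius}
Let $p\geq0$ be the characteristic of $\kappa$. For every prime $q\neq p$, we have $\ell_\kappa(\m^{tC_q})\simeq0$. If $p=0$, then $\ell_\kappa(\varepsilon)$ is an equivalence. If $p>0$, then $\ell_\kappa$ takes
\[
 (\varepsilon,f_p)\colon\Hc\to\m\oplus\m^{tC_p}
\]
to an equivalence.
\end{thm}

We will deduce this from a statement about the cochain algebras
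\[
 \Ac_r=C^*(\B S_r;\kappa)[e_r^{-1}],\qquad\Bc_{q,s}=C^*(\B(C_q\wr S_s);\kappa)[e_{qs}^{-1}].
\]
Note that $\Ac_1=\kappa$, and that $\Bc_{q,s}$ is an algebra over $\Ac_{qs}$. We write $L$ for the free loop space.

\begin{prop}\label{prop:loops}
Let $r>1$. The algebra $\Ac_r$ vanishes unless $p>0$ and $r$ is a power of $p$. In that case, the natural map
\[
 \THH(\Ac_r/\kappa)\to C^*(L\B S_r;\kappa)[e_r^{-1}]
\]
is an equivalence. The target is $\Ac_r\times\Bc_{p,r/p}$, where the two factors correspond to the identity and to a product of $r/p$ disjoint $p$-cycles.
\end{prop}
\begin{proof}
The case $p=0$ is clear, so assume $p>0$. We use the following form of Quillen's theorem \cite{quillen}, due to Mathew, Naumann and Noel \cite{MNN}. For a finite group $G$, the Borel $G$-spectrum of $\kappa$ is nilpotent for the family of elementary abelian $p$-subgroups. Consequently, for a finite-dimensional $\kappa[G]$-module $N$ and a class $e\in H^*(G;\kappa)$,
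\begin{equation}\label{eq:quillen}
 C^*(G;N)[e^{-1}]\simeq\lim_{G/E}C^*(E;N)[e^{-1}],
\end{equation}
where $G/E$ runs over the orbits with elementary abelian stabilizers.

The class $e_r$ restricts to zero on every non-transitive subgroup of $S_r$. A transitive elementary abelian $p$-subgroup $E$ acts regularly. It exists only if $r$ is a power of $p$, which proves the first claim. It is then unique up to conjugacy, it is its own centralizer, and its Weyl group is $W=\mathrm{Aut}(E)$.

The component of $g$ in $L\B S_r$ is the classifying space of the centralizer of $g$. By \eqref{eq:quillen}, it survives the inversion of $e_r$ only if $g$ commutes with a conjugate of $E$, and thus lies in it. Then $g$ is either trivial or a product of $r/p$ disjoint $p$-cycles, with centralizer $C_p\wr S_{r/p}$. This proves the last claim.

For a finite-dimensional $\kappa[S_r]$-module $N$, set $\gamma(N)=C^*(S_r;N)[e_r^{-1}]$ and $\gamma'(N)=C^*(E;N)[e_r^{-1}]$. By \eqref{eq:quillen}, we have $\gamma(N)\simeq\gamma'(N)^{hW}$. Let $\Lambda\subset\pi_*\gamma'(\kappa)$ be the subalgebra generated by $e_r^{-1}$ and the first Chern classes of the characters of $E$. The restriction of $e_r$ is the product of the classes $c_1(\chi)$ for $\chi\neq1$, so these are all invertible in $\Lambda$. For $w\neq1$ in $W$, there is a character with $w\chi\neq\chi$, and $wc_1(\chi)-c_1(\chi)$ is then invertible.

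Therefore $\Lambda$ is a $W$-Galois extension of $\Lambda^W$ \cite[Thm.~1.3]{CHR}. By Galois descent, $\pi_*\gamma'(N)$ has no higher $W$-cohomology and
\[
 \pi_*\gamma'(N)\cong\Lambda\otimes_{\Lambda^W}\pi_*\gamma(N).
\]
Hence $\gamma'(\kappa)$ is faithfully flat over $\Ac_r$, and $\gamma'(\kappa)\otimes_{\Ac_r}\gamma(N)\simeq\gamma'(N)$. The functor $\gamma'$ is monoidal, since every finite-dimensional $\kappa[E]$-module is an iterated extension of trivial ones. By faithful flatness,
\begin{equation}\label{eq:kunneth}
 \gamma(N_1)\otimes_{\Ac_r}\gamma(N_2)\simeq\gamma(N_1\otimes_\kappa N_2).
\end{equation}

For a finite-dimensional module $N$ over $S_r\times S_r$, restriction to the diagonal gives a map
\[
 \Ac_r\otimes_{\Ac_r\otimes_\kappa\Ac_r}C^*(S_r\times S_r;N)[(e_r\otimes e_r)^{-1}]\to\gamma(N).
\]
By \eqref{eq:kunneth}, it is an equivalence when $N$ is an external tensor product. Let $P\subset S_r$ be a Sylow $p$-subgroup. Any $N$ is a retract of the module induced from its restriction to $P\times P$, and that module is an iterated extension of copies of $\kappa[S_r/P]\boxtimes\kappa[S_r/P]$. So the map is always an equivalence. For $N$ the module of functions on $S_r$, it is the map of the statement.
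\end{proof}

\subsection{Proof of Theorem \ref{thm:frobenius}}

\paragraph{Unstable distributions}
Let $Z$ be a point or $\B C_q$, and let $\Nc(Z)=\coprod_{r\geq1}(Z^r)_{hS_r}$ be the free non-unital $\EE_\infty$-monoid on $Z$. The multiplicative monoid $\Omega^\infty\m^Z$ is the monoid of multiplicative maps $\Nc(Z)\to\Omega^\infty\m$. Evaluation is a map of non-unital $\EE_\infty$-rings $\Sigma^\infty\Omega^\infty\m^Z\to\m^{\Nc(Z)}$, natural for all monoid maps between the $\Nc(Z)$. By Lemma \ref{lem:ell}(b), it induces a map of non-unital $\EE_\infty$-algebras
\[
 \Dc(Z):=\ell_\kappa(\Sigma^\infty\Omega^\infty\m^Z)\to C^*(\Nc(Z);\kappa).
\]
By Corollary \ref{cor:linear}, this map identifies $\pi_*\Dc(Z)$ with the cohomology classes supported on finitely many components. In particular $\Dc(Z)$ has orthogonal idempotents $1_r$, and the summand cut out by $1_r$ is the $\EE_\infty$-algebra of cochains on $(Z^r)_{hS_r}$.

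The $q$-th power map $\Omega^\infty\m\to\Omega^\infty\m^{\B C_q}$ comes from the monoid map $\Nc(\B C_q)\to\Nc(*)$ that extends $\B C_q\to\B S_q$. On distributions, it is therefore the restriction along the inclusions $C_q\wr S_s\subset S_{qs}$.

\paragraph{Stabilization}
On suspension spectra, the Tate diagonal is induced by the diagonal of spaces, as a lax symmetric monoidal transformation \cite[Lem.~IV.3.1 and its proof]{NS}. We thus have a commutative square of non-unital $\EE_\infty$-rings
\begin{equation}\label{eq:square}
\begin{array}{ccc}
 \Sigma^\infty\Omega^\infty\m&\longrightarrow&\Sigma^\infty\Omega^\infty\m^{\B C_q}\\
 \downarrow&&\downarrow\\
 \m&\longrightarrow&\m^{tC_q}.
\end{array}
\end{equation}
The top map is the power map and the bottom map is the Tate-valued Frobenius. The right map is equivariant for $S^1/C_q$, which acts on $\B C_q=ES^1/C_q$.

We compute the vertical maps with Corollary \ref{cor:linear}. The module $\Sigma^j\Sym^r(\Sigma^{-j}R)$ is the $R$-linear Thom spectrum of $-j\rho_r$ over $\B S_r$, and the transition maps are induced by $S^0\to S^{\rho_r}$. Using Thom isomorphisms for even $j$, we find that $\Dc(*)\to\ell_\kappa(\m)$ is the sum of the localizations $C^*(\B S_r;\kappa)\to\Ac_r$.

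Similarly, $\m^{tC_q}\simeq\colim_i\Map_R(N_i,\m)$ with $N_i=R\otimes(S^{-i\rho_q})_{hC_q}$. The module $\Sigma^j\Sym^s(\Sigma^{-j}N_i)$ is the Thom spectrum of $-j\rho_s-i\rho_q^{\oplus s}$ over $\B(C_q\wr S_s)$. Since $\rho_{qs}$ restricts to $\rho_s\oplus\rho_q^{\oplus s}$, the map $\Dc(\B C_q)\to\ell_\kappa(\m^{tC_q})$ is the sum of the localizations $C^*(\B(C_q\wr S_s);\kappa)\to\Bc_{q,s}$.

In both cases, the multiplicative monoid $\Omega^\infty\m^Z$ acts on each term of the colimit, and evaluation takes this action to the cup product on the cohomology of the Thom spectra. So these maps are localizations of algebras, and
\[
 \ell_\kappa(\m)\simeq\bigoplus_{r\geq1}\Ac_r,\qquad\ell_\kappa(\m^{tC_q})\simeq\bigoplus_{s\geq1}\Bc_{q,s}.
\]
For $q\neq p$, the algebra $\Ac_{qs}$ vanishes by Proposition \ref{prop:loops}, and hence so does $\Bc_{q,s}$. This is the first assertion of the theorem.

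\paragraph{Conclusion}
By Lemma \ref{lem:ell}(b), we have $\ell_\kappa\THH(\Oo)\simeq\THH(\ell_\kappa\Oo/\kappa)$. The quotient of $\ell_\kappa\Oo$ by $\ell_\kappa(\m)$ is its localization at the idempotents $1-1_r$. Hochschild homology commutes with localization, so
\[
 \ell_\kappa(\Hc)\simeq\bigoplus_{r\geq1}\THH(\Ac_r/\kappa).
\]
The maps $\varepsilon$ and $f_p$ respect the decomposition by the idempotents $1_r$. The summand $r=1$ is $\kappa$ on both sides, and the summands where $\Ac_r$ vanishes are zero on both sides. This settles the case $p=0$.

It remains to consider $r=ps$ a power of $p$. The map $\THH(B)\to B^{tC_p}$ is the $S^1$-equivariant $\EE_\infty$-map that extends the Tate-valued Frobenius \cite[\S IV.2]{NS}. By \eqref{eq:square}, the map
\[
 \THH(\Ac_r/\kappa)\to\Ac_r\times\Bc_{p,s}
\]
is therefore the equivariant $\EE_\infty$-map that extends the identity and the restriction. By the universal property of $\THH$, it is induced by the equivariant map
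\[
 \B S_r\sqcup\B(C_p\wr S_s)\to L\B S_r
\]
adjoint to the evident map to $\B S_r$. The circle acts trivially on the first component. On the second, the orbit of the base point is the central element $(g,\dots,g)$, for a generator $g$ of $C_p$. So this map is the inclusion of the two components of Proposition \ref{prop:loops}, and that proposition completes the proof. \qed

\section{The formalization of K-theory}

\subsection{Main theorem}

\begin{thm}\label{thm:main}
For any connective, possibly non-unital, $\EE_1$-algebra $A$ over $R$, the map $\ch\colon\bK_A\to\TCp(A/R;\m)$ is a formal equivalence. Equivalently, $\form\bK_A(B)\simeq\TCp(A/R;\m)$.
\end{thm}

Both sides preserve sifted colimits in $A$, and acyclic functors are closed under colimits. It thus suffices to treat $A=A(\Ss^{\oplus d})$. We will in fact let $V$ range over all finite connective spectra, and consider
\[
 F'(V)\to F(V)=\bK_{A(V)}\xrightarrow{\ \ch\ }G(V)=\TCp(A(V)/R;\m).
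\]
Here $F'(V)(B)=\K(B\oplus J,J)$, where $J=\bigoplus_{n\geq1}V^{\otimes n}\otimes\m$. The map $F'(V)\to F(V)$ is obtained from the map of Theorem \ref{thm:excision}, for the algebra $R\otimes\Ss\langle V\rangle$, by splitting off $\K(B,\m)$. It is thus a formal equivalence.

\paragraph{Gradings}
For a graded algebra $B$, let $V\circ B$ be the graded ring $\bigoplus_{n\geq0}V^{\otimes n}\otimes B_n$. It is the diagonal part of the bigraded ring $\Ss\langle V\rangle\otimes B$. We set
\[
 F^\gr(V)(B)=\K\bigl(V\circ B,(V\circ B)_{>0}\bigr),\qquad G^\gr(V)(B)=\bigoplus_{n\geq1}\bigl(\THH(V)_n\otimes B_n\bigr)^{hS^1}.
\]
Both functors vanish on algebras concentrated in weight $0$. The bigraded map $\THH(V\circ B)\to\THH(\Ss\langle V\rangle)\otimes B$ lands in the diagonal part. For $B$ Artinian, the sum defining $G^\gr$ is finite, so the trace gives a map $F^\gr(V)\to G^\gr(V)$.

By Lemmas \ref{lem:kan} and \ref{lem:free}, its Kan extension is a map $F'(V)\to G(V)$. It agrees with the composite above when $V=\Ss^{\oplus d}$. It then does so naturally in $V$, because $F'$ is left Kan extended from these spectra by Lemma \ref{lem:sifted}.

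\begin{lem}\label{lem:polynomial}
The functors $V\mapsto\ell_n(F^\gr(V))(\kappa)$ and $V\mapsto\ell_n(G^\gr(V))(\kappa)$ are $n$-excisive.
\end{lem}
\begin{proof}
Recall that $n$-excisive functors to spectra are closed under limits and colimits. Let $N(V)$ be a finite sum of shifts of modules $R\otimes((V^\vee)^{\otimes j})_{hC}$, each placed in weight $j>0$, with $C$ a subgroup of $S_j$. By Lemma \ref{lem:linear}, $\ell_n(\Sigma^\infty_+\V(N(V)))(\kappa)$ is a limit of shifts of the functor $V\mapsto V^{\otimes n}\otimes\kappa$. It is therefore $n$-excisive. The $j$-th summand of $G^\gr(V)$ is $\Map_R(N(V),\m)$ for $N(V)=\Sigma^{-1}R\otimes((V^\vee)^{\otimes j})_{hC_j}$. Writing it as $\colim_i\Sigma^{-i}\Sigma^\infty\V(\Sigma^{-i}N(V))$ proves the claim for $G^\gr$.

For $F^\gr$, we may restrict to algebras $B$ of weights $\leq n$. Consider the category of connective graded ring spectra $C$ of weights in $[0,n]$. It is freely generated under sifted colimits by the free objects on finitely many generators of degree $0$. By Lemma \ref{lem:sifted}, the functor $C\mapsto\K(C,C_{>0})$ preserves sifted colimits. So it is a colimit of shifts of the functors corepresented by these free objects. As a functor of $(V,B)$, the restriction of $F^\gr$ is thus a colimit of shifts of functors
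\[
 \Sigma^\infty_+\prod_{i=1}^a\Omega^\infty\bigl(V^{\otimes j_i}\otimes B_{j_i}\bigr).
\]
The factors with $j_i=0$ do not depend on $V$, and the product of the others has the form $\V(N(V))$. We conclude by the monoidality of $(\ell_n)_n$.
\end{proof}

\paragraph{Derivatives}
For $d\geq0$ and a functor $\Phi$ on finite connective spectra, we set
\[
 \partial_d\Phi=\colim_k\Sigma^{-k}\bigl(\Phi(\Ss^{\oplus d}\oplus\Sigma^k\Ss)/\Phi(\Ss^{\oplus d})\bigr).
\]

\begin{lem}\label{lem:calculus}
Let $\Phi$ be an $n$-excisive functor to spectra. If $\Phi(0)\simeq0$ and $\partial_d\Phi\simeq0$ for all $d$, then $\Phi\simeq0$.
\end{lem}
\begin{proof}
We argue by induction on $n$, the case $n=0$ being clear. The $n$-th cross effect of $\Phi$ is exact in each variable. The functor $W\mapsto\mathrm{cr}_n\Phi(\Ss,\dots,\Ss,W)$ is a retract of $W\mapsto\Phi(\Ss^{\oplus n-1}\oplus W)/\Phi(\Ss^{\oplus n-1})$. So $\mathrm{cr}_n\Phi(\Ss,\dots,\Ss)$ is a retract of $\partial_{n-1}\Phi\simeq0$. Hence $\mathrm{cr}_n\Phi$ vanishes, and $\Phi$ is $(n-1)$-excisive \cite[\S6.1.3--6.1.4]{HA}.
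\end{proof}

\begin{prop}\label{prop:derivative}
For all $d$ and $\kappa$, the map $\ell_\kappa(\partial_dF)\to\ell_\kappa(\partial_dG)$ is an equivalence.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $H(V)$ be the fiber of $F^\gr(V)\to G^\gr(V)$, so that $U_!H(V)$ is the fiber of $F'(V)\to G(V)$. By excision and Lemma \ref{lem:ell}(a), naturally in $V$,
\[
 \bigoplus_n\ell_n(H(V))(\kappa)\simeq\ell_\kappa\bigl(\fib(F(V)\to G(V))\bigr).
\]
The operators $\partial_d$ commute with $\ell_\kappa$ and with sums. By Proposition \ref{prop:derivative}, they kill the right-hand side, and hence each summand on the left. These summands are polynomial by Lemma \ref{lem:polynomial}, and they vanish at $V=0$. By Lemma \ref{lem:calculus}, they are zero.

Since $U_!H(V)$ is positively graded, it is acyclic by Proposition \ref{prop:detect}. So $F'(V)\to G(V)$ is a formal equivalence, and so is $F(V)\to G(V)$.
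\end{proof}

\subsection{Proof of Proposition \ref{prop:derivative}}

Let $V=\Ss^{\oplus d}\oplus W$ with $W=\Sigma^k\Ss$ and $k\geq1$. Write $\THH(\Ss\langle V\rangle)=\bigoplus_{a\geq0}Q_a$, graded by the number of letters $W$. For $a\geq1$ we have
\[
 Q_a\simeq\bigoplus_\omega S^1_+\otimes_{C_\omega}W^{\otimes a}.
\]
The sum runs over the cyclic words $\omega$ in $d+1$ letters that contain $W$ exactly $a$ times, and $C_\omega$ is the group of rotations that preserve $\omega$. This group acts freely on the occurrences of $W$, so $Q_a$ is induced from $C_a$. The Frobenius $\varphi_q$ maps $Q_a$ to $Q_{qa}^{tC_q}$.

By Theorem \ref{thm:DGM} and Lemma \ref{lem:free}, the map $F(V)/F(\Ss^{\oplus d})\to G(V)/G(\Ss^{\oplus d})$ takes the form
\[
 \TC(Q_{\geq1}\otimes\Hc)\to\bigoplus_{a\geq1}G_a,\qquad G_a=(Q_a\otimes\m)^{hS^1}.
\]
Its components are given by $\TC\to(-)^{hS^1}$, the projection onto $Q_a$, and $\varepsilon$. We write $\partial$ for $\colim_k\Sigma^{-k}$.

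\paragraph{The source}
Filter $Q_{\geq1}\otimes\Hc$ by the cyclotomic spectra $Q_{\geq a}\otimes\Hc$. The graded pieces $Q_a\otimes\Hc$ have zero Frobenius. They are connective and induced from finite subgroups, so their $S^1$-Tate constructions are profinitely complete. By the formula of \cite[\S II.4]{NS}, we get
\[
 \TC(Q_a\otimes\Hc)\simeq\Sigma(Q_a\otimes\Hc)_{hS^1},
\]
which is $ka$-connective. The filtration converges by connectivity, so $\TC(Q_{\geq2}\otimes\Hc)$ is $2k$-connective and is killed by $\partial$.

The spectrum $Q_1$ is a sum of copies of $S^1_+\otimes W$, indexed by the words $w$ in $d$ letters. Hence the map $\TC(Q_{\geq1}\otimes\Hc)\to(Q_1\otimes\Hc)^{hS^1}$ induces an equivalence
\[
 \partial_dF\simeq\bigoplus_w\Sigma\Hc.
\]

\paragraph{The target}
The word $\omega$ contributes $\colim_k\Sigma(S^{k\rho_a}\otimes\m)^{hC_\omega}$ to $\partial G_a$. If $C_\omega$ is not transitive on the occurrences of $W$, then $\rho_a$ has a nonzero fixed vector. The transition maps are then null. Otherwise $\omega=(wW)^a$ for a unique $w$, and $C_\omega=C_a$.

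In the latter case, the contribution is $\Sigma\m$ for $a=1$ and $\Sigma\m^{tC_q}$ for $a=q$ prime. It vanishes when $a$ is composite. Indeed, as $\m$ is bounded, it suffices to check this for Eilenberg--MacLane spectra. The restriction of $e_a$ to $C_a$ is $(a-1)!$ times a generator of $H^{2a-2}(C_a;\Z)=\Z/a$, and so has square zero.

By the first assertion of Theorem \ref{thm:frobenius}, only $G_1$ and $G_p$ contribute to $\ell_\kappa(\partial_dG)$, where $p$ is the characteristic of $\kappa$. If $p=0$, only $G_1$ does.

\paragraph{The map}
The component $\partial_dF\to\partial G_1$ is $\bigoplus_w\Sigma\varepsilon$. Assume now $p>0$, and consider the maps
\[
 G_p\xrightarrow{\ \mathrm{can}\ }\bigl((Q_p\otimes\m)^{tC_p}\bigr)^{hS^1}\xleftarrow{\ \psi\ }\bigl(Q_1\otimes\m^{tC_p}\bigr)^{hS^1},
\]
where $\psi$ is given by $\varphi_p\colon Q_1\to Q_p^{tC_p}$ and the lax monoidal structure of the Tate construction.

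The fiber of $\mathrm{can}$ is $\Sigma(Q_p\otimes\m)_{hS^1}$ by \cite[Lem.~II.4.2]{NS}, since $Q_p$ is induced from $C_p$. It is $pk$-connective, so $\partial(\mathrm{can})$ is an equivalence.

The map $\psi$ is an equivalence too. Indeed, $Q_p$ is the suspension spectrum of a finite-dimensional $S^1$-complex, and $\varphi_p$ identifies $Q_1$ with the suspension spectrum of its $C_p$-fixed points. The quotient by the fixed points is a finite-dimensional free $C_p$-complex, and does not contribute to the Tate construction. On the fixed points, the Tate construction commutes with the sum over $w$ because $\m$ is bounded.

By the definition of $\TC$, the two maps
\[
 \TC(Q_{\geq1}\otimes\Hc)\rightrightarrows\bigl((Q_p\otimes\Hc)^{tC_p}\bigr)^{hS^1}
\]
given by $\mathrm{can}$ on the component $Q_p$ and by $\varphi_p$ on the component $Q_1$ are naturally homotopic. The Frobenius of $Q_{\geq 1}\otimes\Hc$ is the product of those of its two factors. After composing with $\varepsilon$, the second map is thus $\psi\circ(\mathrm{id}_{Q_1}\otimes f_p)^{hS^1}$. So the component $\partial_dF\to\partial G_p$ is identified with $\bigoplus_w\Sigma f_p$.

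The map $\partial_dF\to\partial G_1\oplus\partial G_p$ is therefore a sum of suspensions of $(\varepsilon,f_p)$. We conclude by Theorem \ref{thm:frobenius}. \qed

\section{Applications}

\subsection{Computations of the tangent complex}

\begin{proof}[Proof of Corollary \ref{intro:cor}]
Assertion (a) and the first part of (b) follow from Theorem \ref{thm:main} and Proposition \ref{prop:kaledin}.

Kaledin \cite{kaledin} proves that $\overline{\HP}(A/k)\to\HP(A/k)$ is an equivalence when $k$ has characteristic $p$ and $A$ is an ordinary algebra that is perfect as a bimodule. For such $A$, we obtain $\TCp(A/k;k)\simeq\HC^-(A/k)$. This applies to the affine open subschemes of a smooth scheme $X$.

We define $\T_{\K(X)}$ using the relative non-connective K-theory of $X\otimes_kB$, which on affine schemes agrees with the connective version. Both this functor and $\HC^-(X/k)\otimes_k\m$ satisfy Zariski descent. They are thus finite limits of their values on the intersections of a finite affine cover. Acyclic functors are closed under finite limits, which proves (b).

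For (c), we must show that $\TCp(\Ss/\Ss;M)\to M^{hS^1}$ is an equivalence. By exactness we may assume $M=\mathbb F_p$. The functors $\TCp(-/\Ss;\mathbb F_p)$ and $\TCp(\mathbb F_p\otimes-/\mathbb F_p;\mathbb F_p)$ preserve sifted colimits and agree on free algebras. So the claim is Kaledin's theorem for the algebra $\mathbb F_p$.

For (d), note that $B\mapsto\fib(\mathrm{pic}(B)\to\mathrm{pic}(k))$ is a formal moduli problem: it is the suspension of the connective spectrum associated with $\G$. By Theorem \ref{thm:main}, any map from $\bK_k$ to a formal moduli problem factors through $B\mapsto\m^{hS^1}$. For the dual numbers $B=k[\epsilon]$, we have $\pi_1(k^{hS^1})=0$. Such a map therefore vanishes on $\K_1(k[\epsilon],(\epsilon))\cong k$, whereas the determinant is injective on this group.
\end{proof}

\subsection{The Loday--Quillen--Tsygan theorem}

\begin{proof}[Proof of Theorem \ref{intro:LQT}]
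Here $R=k$ is a field. Write $\Gamma=\bigoplus_{r\geq0}\Gamma^r$ and $T_A=\TCp(A/k;k)$, so that $\TCp(A/k;\m)\simeq T_A\otimes_k\m$. For any $T\in\Mod_k$ we have
\[
 \Dist\bigl(\Omega^\infty(T\otimes_k\m)\bigr)\simeq\Gamma(T).
\]
This is Corollary \ref{cor:linear} when $T$ is perfect, and both sides preserve filtered colimits. The functor $\Gamma$ also preserves realizations: it preserves those of skeletal objects as in Lemma \ref{lem:free}, and any realization is a filtered colimit of these.

By Theorem \ref{thm:excision}, $\Dist(\hBGL(A))\simeq\Dist(\Omega^\infty\bK_A)$ for unital $A$. It remains to prove that
\[
 \Dist(\Omega^\infty\bK_A)\to\Gamma(T_A)
\]
is an equivalence. We do so for all non-unital $A$. Since $\bK_A$ has connective values, both sides preserve sifted colimits in $A$, and we may assume $A=A(V)$ with $V=\Ss^{\oplus d}$.

The spaces $\Omega^\infty F'(V)$ and $\Omega^\infty F(V)$ are the quotients of the two K-theory spaces of Theorem \ref{thm:excision} by the action of $\Omega^\infty\K(B,\m)$. By Lemma \ref{lem:ideal}(a), they have the same distributions. We are left with the map of augmented $\EE_\infty$-algebras
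\[
 f\colon\Dist(\Omega^\infty F'(V))\to\Gamma(T_A).
\]
By Lemma \ref{lem:kan}, it comes from $\Omega^\infty F^\gr(V)\to\Omega^\infty G^\gr(V)$. It is thus a map of graded algebras, both equal to $k$ in weight $0$.

The $j$-fold bar construction of $f$ is the map $\Dist(\Omega^\infty\Sigma^jF'(V))\to\Gamma(\Sigma^jT_A)$. Desuspending the augmentation ideals and passing to the colimit over $j$, we obtain the map $\ell_k(F'(V))\to\ell_k(G(V))$. It is an equivalence by Theorems \ref{thm:excision} and \ref{thm:main}.

Suppose that $f$ is an equivalence in weights $<n$. In weight $n$, the bar construction then merely suspends the cofiber of $f$. This cofiber is thus unchanged in the colimit, and so it vanishes. By induction on $n$, the map $f$ is an equivalence.
\end{proof}

\end{document}
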